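# The Deformation Openness of Big Fundamental Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the general fibers of the Shafarevich maps have bounded degree in a smooth projective family. It follows that the Γ-dimension is lower semicontinuous in the Zariski topology. In particular, a big fundamental group stays big under small projective deformations, as conjectured by de Oliveira, Katzarkov and Ramachandran. No linearity or residual finiteness of the group is assumed. The proof uses the recent theorems on non-vanishing and log abundance.

## 0. Introduction

The Shafarevich map of Kollár [Ko1] and Campana [Ca1] contracts the part of a variety which is invisible to its fundamental group.

**Definition 0.1.** Let $X$ be a smooth complex projective variety. Its *Shafarevich map* is the rational fibration $\mathrm{sh}_X\colon X\dashrightarrow \mathrm{Sh}(X)$ characterized as follows: a subvariety $V$ through a very general point is contracted if and only if $\pi_1(V^\nu)\to\pi_1(X)$ has finite image, where $V^\nu$ is the normalization.

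The number $\gamma d(X):=\dim \mathrm{Sh}(X)$ is the *Γ-dimension* of $X$. We call $\pi_1(X)$ *big* (or *generically large*) if $\gamma d(X)=\dim X$.

In a smooth projective family, the locus $\{\gamma d\le d\}$ is easily seen to be a countable union of closed analytic subsets. Such a union could be dense without being the whole base. The following conjecture of [DKR] excludes this for big fundamental groups.

**Conjecture 0.2.** *Let $\mathcal X\to\mathbb D$ be a smooth projective family over a disk. If $\pi_1(X_0)$ is big, then $\pi_1(X_t)$ is big for all small $t$.*

Claudon [Cl] treated surfaces and certain families of threefolds. In arbitrary dimension, Deng, Mese and Wang [DMW] used pluriharmonic maps to settle the linear case.

**Theorem 0.3.** *Conjecture 0.2 holds if $X_0$ carries a big complex local system, that is, one with infinite monodromy on the normalization of every positive-dimensional subvariety through a very general point.*

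We remove all assumptions on the group.

**Main Theorem (see Corollary 2.4).** *Let $f\colon\mathcal X\to S$ be a smooth projective morphism of complex spaces with connected fibers. For every $d$, the set*
$$\{s\in S\mid \gamma d(X_s)\le d\}$$
*is a closed analytic subset of $S$. It is Zariski closed if $f$ is algebraic. In particular, Conjecture 0.2 is true. The same statements hold for the algebraic fundamental group.*

The main point is a bound on the degree of the general fiber of $\mathrm{sh}_{X_s}$ (Theorem 2.3). We reach $\mathrm{sh}_{X_s}$ from the constant map by successive refinements of bounded degree. Suppose that the fiber at one stage has infinite image $N$ in $\pi_1(X_s)$. There are two cases.

1. No subgroup of finite index of $N$ has positive first Betti number. Then the fiber maps onto an orbifold of general type (Proposition 2.1), and effective birationality bounds this map.
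2. Some such subgroup has positive first Betti number. Then we obtain a Hodge structure (Theorem 1.8), and topology bounds the corresponding map to an abelian variety.

This division follows Campana's theory of orbifold bases [Ca2]. The bound in the first case is an orbifold form of the argument of [Ma] and [HM] for the Iitaka–Severi problem.

One input is very recent: non-vanishing and log abundance, from the preprint [OAI]. We use it as a black box, only through Theorem 1.2 and only in dimensions smaller than $\dim X_s$. So for $\dim X_s\le4$ the classical theory of threefolds suffices. We do not prove the stronger conjecture that $\gamma d(X_s)$ is locally constant (see [Ko2], [Cl]).

**Notation and Convention.**

1. We work over $\mathbb C$, and varieties are irreducible.
2. Throughout, $\Gamma(X)$ denotes either always $\pi_1(X)$, or always its image in the profinite completion. We take $\mathrm{sh}_X$ and $\gamma d(X)$ with respect to $\Gamma(X)$. The second choice gives the statements on the algebraic fundamental group.
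3. For a homomorphism $\rho\colon\pi_1(Y)\to N$ and a subvariety $V\subset Y$, we write $\rho(V)$ for the image of $\pi_1(V^\nu)$, defined up to conjugacy. One may replace $V^\nu$ by a resolution, or by a non-empty smooth Zariski open subset of $V$.
4. A *fibration* is a dominant rational map $u\colon Y\dashrightarrow Z$ such that $\mathbb C(u):=u^*\mathbb C(Z)$ is algebraically closed in $\mathbb C(Y)$. Its general fibers are taken to be closed in $Y$. We say that $u$ *factors through* $h$ if $\mathbb C(u)\subset\mathbb C(h)$.
5. Let $W$ be normal and let $\Theta=\sum(1-\frac1{m_D})D$ have *standard coefficients*, i.e., the $m_D$ are positive integers. Then $\pi_1^{\rm reg}(W,\Theta)$ is the quotient of $\pi_1(W_{\rm reg}\setminus\operatorname{Supp}\Theta)$ by the normal subgroup generated by the $\gamma_D^{m_D}$, where $\gamma_D$ is a meridian of $D$.

## 1. Preliminaries

**Theorem 1.1 (Kollár, Campana).** *Let $Y$ be a smooth projective variety and $\rho\colon\pi_1(Y)\to N$ a surjection. There is a fibration $\mathrm{sh}_\rho$ of $Y$ which contracts a subvariety $V$ through a very general point if and only if $\rho(V)$ is finite.*

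*Proof.* See [Ko1] and [Ca1]. ∎

**Theorem 1.2.** *Let $(Z,\Delta)$ be a projective $\mathbb Q$-factorial klt pair of positive dimension with rational boundary, such that $K_Z+\Delta$ is not big. Then there are a birational contraction $Z\dashrightarrow Z'$ and a morphism $h\colon Z'\to Z''$ of normal projective varieties with connected fibers, with the following properties.*

1. *The pair $(Z',\Delta')$ is klt, where $\Delta'$ is the push-forward of $\Delta$.*
2. *$\dim Z''<\dim Z$.*
3. *For the general fiber $W$ of $h$ and $\Theta=\Delta'|_W$, either $-(K_W+\Theta)$ is ample or $K_W+\Theta\sim_{\mathbb Q}0$.*

*Proof.* If $K_Z+\Delta$ is not pseudo-effective, take a Mori fiber space [BCHM]. Otherwise we use two results of [OAI] (see also [Su]):

- a pseudo-effective canonical divisor on a smooth projective variety has an effective multiple;
- a nef log canonical divisor of a projective klt pair with rational boundary is semiample.

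By [Ha], the first gives a minimal model $(Z',\Delta')$. The second gives $h$. ∎

**Theorem 1.3 (Hacon–McKernan–Xu).** *For each $p$ there is an integer $m(p)>0$ with the following property. If $(Z,\Delta)$ is a $p$-dimensional projective klt pair with standard coefficients and $K_Z+\Delta$ is big, then $|\lfloor m(p)(K_Z+\Delta)\rfloor|$ defines a birational map.*

*Proof.* See [HMX, Theorem 1.3]. ∎

**Definition 1.4** (cf. [Ca2]). Let $u\colon Y\dashrightarrow Z$ be a fibration of smooth projective varieties. Resolve it by a morphism $\hat u\colon\hat Y\to Z$ with $\hat Y$ smooth and projective. For a prime divisor $D\subset Z$, let $m_D$ be the greatest common divisor of the multiplicities of those components of $\hat u^*D$ which dominate $D$. Put $\Delta=\sum(1-\frac1{m_D})D$.

We call $(Z,\Delta)$ a *good base* of $u$ if

1. $\operatorname{Supp}\Delta$ has simple normal crossings, and
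2. every prime divisor of $Y$ dominates $Z$ or a divisor of $Z$.

**Lemma 1.5.** *Let $u$ be a fibration of a smooth projective variety $Y$ with general fiber $F$, and let $\rho\colon\pi_1(Y)\to N$ be a surjection.*

1. *After a birational change of its target, $u$ has a good base $(Z,\Delta)$.*
2. *The subgroup $\rho(F)$ is normal, and $N_u:=N/\rho(F)$ is naturally a quotient of $\pi_1^{\rm reg}(Z,\Delta)$.*
3. *Put $p=\dim Z$. Every section of $\lfloor m(K_Z+\Delta)\rfloor$ pulls back to a regular section of $\operatorname{Sym}^m\Omega^p_Y$.*

*Proof.* (1) Start with any smooth projective model of the target. Only finitely many prime divisors of $Y$ are mapped into codimension at least two. Each induces a divisorial valuation of $\mathbb C(u)$, which we extract by blowing up. Then take a log resolution of the boundary. The new boundary is supported on the strict transform of the old one and the exceptional divisors.

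(2) Let $\hat u$ be smooth over a dense open set $Z^*\subset Z$, and put $Y^*=\hat u^{-1}(Z^*)$. Taking $F$ in $\hat Y$, the sequence
$$\pi_1(F)\to\pi_1(Y^*)\to\pi_1(Z^*)\to1$$
is exact, and $\pi_1(Y^*)\to\pi_1(\hat Y)=\pi_1(Y)$ is onto. So $\rho(F)$ is normal and $\pi_1(Z^*)$ surjects onto $N_u$.

Let $E$ be a component of $\hat u^*D$ of multiplicity $a$ which dominates $D$. A meridian of $E$ is trivial in $\pi_1(\hat Y)$ and maps to a conjugate of $\gamma_D^a$. Hence $\gamma_D^{m_D}=1$ in $N_u$.

(3) It suffices to check this at the general point of each prime divisor $E\subset Y$. There is no pole if $E$ dominates $Z$. Otherwise $E$ dominates some $D$ with multiplicity $a\ge m_D$. The pull-back of a local generator of $K_Z$ vanishes along $E$ to order at least $a-1$, and
$$m(a-1)\ge am\left(1-\tfrac1{m_D}\right).\qquad∎$$

The next lemma applies the $L^2$ proof of Nori's weak Lefschetz theorem, due to Napier and Ramachandran [NR], to the diagonal. We write $S^{[i]}\Omega_Y$ for the reflexive hull of $\operatorname{Sym}^i\Omega^1_Y$.

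**Lemma 1.6.** *Let $Y$ be a normal projective variety with $K_Y\sim0$. Assume that for every ample line bundle $H$ we have $H^0(Y,S^{[i]}\Omega_Y\otimes H)=0$ for $i\gg0$. Then $\pi_1(Y_{\rm reg})$ is finite.*

*Proof.* Put $U=Y_{\rm reg}$ and $l=\dim Y$. Let $M\to U\times U$ be the connected covering given by the diagonal subgroup of $\pi_1(U)\times\pi_1(U)$. It has $\#\pi_1(U)$ sheets, and the diagonal lifts to a closed submanifold $U\subset M$. Take a very ample $H$, and denote by $L$ both $H\boxtimes H$ and its pull-back to $M$. Set
$$\mathcal V=H^0(M,K_M\otimes L^{2l+1}).$$

Filter $\mathcal V$ by the order of vanishing along $U$. A non-zero section has finite order, since $M$ is connected. The $i$-th graded piece embeds into the space of holomorphic sections of $\operatorname{Sym}^i\Omega^1_U\otimes H^{4l+2}$. By reflexivity and GAGA, this space is $H^0(Y,S^{[i]}\Omega_Y\otimes H^{4l+2})$. The assumption now shows that $\dim\mathcal V<\infty$.

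Fix $v\in U\times U$. The sections of $L$ on $Y\times Y$ which vanish at $v$ define a semipositive singular metric on $L^{2l}$. It is smooth off $v$ and behaves like $|z|^{-4l}$ at $v$. Multiply it by a Fubini–Study metric on $L$ and pull back to $M$.

Let $v_1,\dots,v_k\in M$ be distinct points over $v$. Choose a compactly supported smooth section $\sigma$ of $K_M\otimes L^{2l+1}$ which is holomorphic near the fiber over $v$ and has prescribed values at the $v_j$.

The quasi-projective manifold $U\times U$ has a complete Kähler metric, hence so does $M$. By the $L^2$ existence theorem [Dem], we can solve $\bar\partial\tau=\bar\partial\sigma$ with $\tau$ square integrable. Since $|z|^{-4l}$ is not locally integrable in dimension $2l$, the section $\tau$ vanishes at each $v_j$. Thus $\sigma-\tau\in\mathcal V$ has the prescribed values, and $k\le\dim\mathcal V$. ∎

The following statement is an instance of Campana's abelianity conjecture. We include a proof and claim no priority for it.

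**Theorem 1.7.** *Let $(W,\Theta)$ be a projective klt pair with standard coefficients. If $-(K_W+\Theta)$ is ample or $K_W+\Theta\sim_{\mathbb Q}0$, then $\pi_1^{\rm reg}(W,\Theta)$ is virtually abelian.*

*Proof.* In the ample case the group is finite by Braun [Br].

In the other case, let $W_1\to W$ be the global index one cover of $K_W+\Theta$. It has ramification index $m_D$ over each prime divisor $D$, and $W_1$ is klt with $K_{W_1}\sim0$. By the decomposition theorem [HP], there is a finite cover, étale in codimension one,
$$W_2=B\times Y_1\times\dots\times Y_k\to W_1.$$
Here $B$ is an abelian variety, and each $Y_j$ is a possibly singular Calabi–Yau or irreducible symplectic variety. The induced homomorphism $\pi_1(W_{2,\rm reg})\to\pi_1^{\rm reg}(W,\Theta)$ has image of finite index.

By Gachet [Ga], extending [HP], the reflexive cotangent sheaf of $Y_j$ is not pseudo-effective. This means that for each ample $H$ there is $c$ such that $H^0(Y_j,S^{[i]}\Omega_{Y_j}\otimes H^b)=0$ whenever $i>cb>0$. So $\pi_1(Y_{j,\rm reg})$ is finite by Lemma 1.6, and $\pi_1(W_{2,\rm reg})$ is virtually abelian. ∎

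The next theorem is the only place where we use that $\Gamma(X)$ is not an arbitrary quotient of $\pi_1(X)$; compare Example 3.1.

**Theorem 1.8.** *Let $g\colon X\dashrightarrow Z$ be a fibration of a smooth projective variety, and let $Y$ be a resolution of a general fiber. Let $N\subset\Gamma(X)$ be the image of $\pi_1(Y)$, let $N'\subset N$ be a characteristic subgroup of finite index, and let $Y'\to Y$ be the corresponding étale cover. Then $H^1(N',\mathbb Q)$ is a Hodge substructure of $H^1(Y',\mathbb Q)$.*

*Proof.* The assertion is birationally invariant, so we may assume that $g$ is a morphism. Choose a smooth dense open set $Z^*\subset Z$ over which $g$ is smooth and has a finite étale multisection $\Sigma$. Put $X^*=g^{-1}(Z^*)$. We may take $Y$ to be a fiber over $Z^*$, with a base point $x$. Since $N$ is normal in $\Gamma(X)$, so is $N'$.

*Step 1. A variation of Hodge structure.* Let $P=X^*\times_{Z^*}X^*$. The first projection is a fiber bundle with fiber $Y$, and the diagonal is a section. Hence
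$$\pi_1(P)=\pi_1(Y)\rtimes\pi_1(X^*).$$
The second projection gives a homomorphism $\pi_1(P)\to\Gamma(X)$ which is the natural map on both factors. So the action of $\pi_1(X^*)$ on $\pi_1(Y)$ covers conjugation in $\Gamma(X)$, and it preserves $\pi_1(Y')$.

The subgroup $\pi_1(Y')\rtimes\pi_1(X^*)$ defines a finite étale cover $P'\to P$. The morphism $P'\to X^*$ is smooth and projective, has fiber $Y'$ over $x$, and has a section $\sigma$ lifting the diagonal. Let $\mathbb V$ be the polarizable variation of Hodge structure on $X^*$ formed by the first rational homology of its fibers.

By Deligne [Del], $\mathbb V$ is semisimple and the algebra of its endomorphisms as a local system carries a Hodge structure. The connected circle group defining this structure fixes the central idempotents. So the isotypic components of $\mathbb V$ are subvariations.

Write $\mathbb V=\mathbb V_0\oplus\mathbb V_1$, where $\mathbb V_0$ is the sum of the isotypic components whose monodromy factors through $\pi_1(X)$, and $\mathbb V_1$ is the sum of the others. The surjection
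$$q\colon H_1(Y',\mathbb Q)=\mathbb V_x\to H_1(N',\mathbb Q)$$
is $\pi_1(X^*)$-equivariant, and the action on its target factors through $\pi_1(X)$. Thus $\mathbb V_{1,x}\subset\ker q$.

It suffices to prove equality. For this we show that the projection $\mathrm{pr}\colon\mathbb V_x\to\mathbb V_{0,x}$ factors through $q$.

*Step 2. A section of an abelian scheme.* The summand $\mathbb V_0$ defines a quotient abelian scheme of $\operatorname{Alb}(P'/X^*)$. Its monodromy factors through $\pi_1(X)$, so it extends to an abelian scheme $\mathcal A\to X$ [Gr, §4]. Let $\Lambda$ be the local system of period lattices of $\mathcal A$.

For $y\in X^*$, let $\Sigma'_y\subset P'_y$ be the preimage of $\{y\}\times\Sigma_{g(y)}$. It is a zero-cycle of constant degree $e>0$. The Albanese classes of the cycles $e\,\sigma(y)-\Sigma'_y$ define a section $\nu$ of $\mathcal A$ over $X^*$.

A rational section of an abelian scheme over a smooth variety is regular [BLR, 8.4]. So $\nu$ has a class in $H^1(X,\Lambda)$. A cocycle representing it gives a homomorphism
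$$r\colon\pi_1(X)\to\Lambda_x\rtimes GL(\Lambda_x).$$
The target is residually finite, so $r$ factors through $\Gamma(X)$.

*Step 3. Restriction to $Y'$.* Pull everything back by $Y'\to Y\subset X^*$. Then $P'$ becomes $Y'\times Y'$, the section $\sigma$ becomes the diagonal, and $\Sigma'_y$ becomes a constant cycle. Up to translation, $\nu$ therefore becomes $e$ times the map $Y'\to\operatorname{Alb}(Y')\to\mathcal A_x$.

Consequently $r(\gamma)=(e\cdot\mathrm{pr}[\gamma],1)$ for $\gamma\in\pi_1(Y')$. As $r$ factors through $\Gamma(X)$, the projection $\mathrm{pr}$ factors through $q$. ∎

**Lemma 1.9.** *Let $X\subset\mathbb P^r$ be an $n$-dimensional variety, and let $g$ and $h$ be fibrations of $X$ with $\mathbb C(g)\subset\mathbb C(h)$. Assume that a very general fiber $G$ of $g$ has a non-constant fibration which factors through $h|_G$ and whose general fiber has degree at most $C$. Then $X$ has a fibration $g'$ with*
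$$\mathbb C(g)\subsetneq\mathbb C(g')\subset\mathbb C(h)$$
*whose general fiber has degree at most $C^n$.*

*Proof.* Put $k=\mathbb C(g)$, $\bar L=\mathbb C(X)\otimes_k\bar k$ and $\bar M=\mathbb C(h)\otimes_k\bar k$. These are fields, and $\bar M$ is algebraically closed in $\bar L$.

The data $X,g,h$ are defined over a countable algebraically closed field. Hence there is a field isomorphism $\bar k\simeq\mathbb C$ which identifies the geometric generic fiber of $g$ with a very general fiber, compatibly with $h$ and with the projective embedding. By assumption, we obtain a field $E$ with $\bar k\subsetneq E\subset\bar M$, algebraically closed in $\bar L$, whose fibration has general fiber of degree at most $C$. The conjugates of $E$ under $\operatorname{Gal}(\bar k/k)$ have the same properties.

Let $E'\subset\bar M$ be the algebraic closure in $\bar L$ of the compositum of all these conjugates. It is already algebraic over the compositum of at most $n$ of them. So a general fiber of its fibration is an irreducible component of an intersection of at most $n$ varieties of degree at most $C$. By Bézout's inequality [F, Example 8.4.2], its degree is at most $C^n$.

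Since $E'$ is Galois stable, $E'=(E'\cap\mathbb C(X))\otimes_k\bar k$. The field $E'\cap\mathbb C(X)$ defines $g'$. ∎

## 2. Proof of the Main Theorem

**Proposition 2.1.** *Let $Y$ be a smooth projective variety and $\rho\colon\pi_1(Y)\to N$ a surjection onto an infinite group. Assume that every subgroup of finite index of $N$ has finite abelianization. Then $Y$ has a non-constant fibration $u$ which factors through $\mathrm{sh}_\rho$ and has a good base $(Z,\Delta)$ with $K_Z+\Delta$ big.*

*Proof.* Consider the fibrations $u$ of $Y$ for which the group $N_u$ of Lemma 1.5 is infinite. The identity is one of them. Choose one whose base has the smallest dimension; it is not constant. Let $(Z,\Delta)$ be a good base of $u$, and let $\rho_u\colon\pi_1(Y)\to N_u$ be the quotient map.

The general fiber of $u$ has trivial image under $\rho_u$, so $v:=\mathrm{sh}_{\rho_u}$ factors through $u$. The general fiber of $v$ has finite image in $N_u$, so $N_v$ is infinite. By minimality, $\mathbb C(v)=\mathbb C(u)$. Since $\rho_u$ is a quotient of $\rho$, it follows that $u$ factors through $\mathrm{sh}_\rho$.

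Suppose that $K_Z+\Delta$ is not big. Take $Z\dashrightarrow Z'\to Z''$ and $(W,\Theta)$ as in Theorem 1.2. The inverse of $Z\dashrightarrow Z'$ is an open immersion outside a subset of codimension at least two. So we have homomorphisms
$$\pi_1^{\rm reg}(W,\Theta)\to\pi_1^{\rm reg}(Z',\Delta')\twoheadrightarrow\pi_1^{\rm reg}(Z,\Delta)\twoheadrightarrow N_u .$$
The first one exists because the general fiber $W$ meets $\operatorname{Sing}Z'$ in codimension at least two and meets $\operatorname{Supp}\Delta'$ generically transversally. The latter fact also shows that $\Theta$ has standard coefficients.

Let $F'$ be a general fiber of the composite fibration $u'\colon Y\dashrightarrow Z''$. A dense open subset of $F'$ maps into $W$. Hence $\rho_u(F')$ lies in the image of $\pi_1^{\rm reg}(W,\Theta)$, and is virtually abelian by Theorem 1.7.

On the other hand, $N_{u'}$ is finite because $\dim Z''<\dim Z$. So $\rho_u(F')$ has finite index in $N_u$. Thus $N_u$ is infinite and virtually abelian, which contradicts the assumption on $N$. ∎

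**Proposition 2.2.** *Let $\mathcal Y\to T$ be a smooth projective morphism with connected fibers over a smooth variety, and let $A$ be a relatively very ample line bundle. Let $\rho_\tau\colon\pi_1(Y_\tau)\to N$, for $\tau\in T$, be surjections onto an infinite group whose kernels correspond under parallel transport.*

*Then there are a constant $C$ and a characteristic subgroup $N'\subset N$ of finite index with the following property. Let $Y'_\tau\to Y_\tau$ be the cover given by $N'$. If $H^1(N',\mathbb Q)$ is a Hodge substructure of $H^1(Y'_\tau,\mathbb Q)$, then $Y_\tau$ has a non-constant fibration which factors through $\mathrm{sh}_{\rho_\tau}$ and whose general fiber has $A$-degree at most $C$.*

*Proof.* Write $Y=Y_\tau$, $Y'=Y'_\tau$, $\rho=\rho_\tau$ and $l=\dim Y$.

*Case 1: every subgroup of finite index of $N$ has finite abelianization.* Put $N'=N$. Choose $a>0$, independent of $\tau$, such that $T_Y\otimes A^a$ is globally generated. Take $u$ and $(Z,\Delta)$ from Proposition 2.1, and put $p=\dim Z$ and $m=m(p)$.

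By Lemma 1.5 (3), a basis $s_0,\dots,s_k$ of $H^0(Z,\lfloor m(K_Z+\Delta)\rfloor)$ pulls back to non-zero sections $\sigma_i$ of $\operatorname{Sym}^m\Omega_Y^p$. They satisfy $\sigma_i=u^*(s_i/s_0)\,\sigma_0$.

The bundle $(\operatorname{Sym}^m\Omega^p_Y)^\vee\otimes A^{mpa}$ is globally generated. So there is a homomorphism
$$\lambda\colon\operatorname{Sym}^m\Omega^p_Y\to A^{mpa}\quad\text{with}\quad\lambda(\sigma_0)\ne0.$$
The sections $\lambda(\sigma_i)$ have the ratios $u^*(s_i/s_0)$, so they define $u$ by Theorem 1.3. A general fiber of $u$ is therefore a component of an intersection of $p$ members of $|A^{mpa}|$. Its degree is at most $(mpa)^p\,c_1(A)^l$. As $p\le l$, this is bounded independently of $\tau$.

*Case 2: some subgroup of finite index of $N$ has infinite abelianization.* Since $N$ is finitely generated, this subgroup contains a characteristic subgroup $N'$ of $N$ of finite index. Then $\mathsf W:=H^1(N',\mathbb Z)$ is a non-zero saturated sublattice of $H^1(Y',\mathbb Z)$. For a basis $w_1,\dots,w_b$ of $\mathsf W$, put
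$$Q_{ij}=\int_{Y'}w_i\wedge w_j\wedge c_1(A)^{l-1},\qquad \theta=\sum_{i<j}(\operatorname{adj}Q)_{ij}\,w_i\wedge w_j\in{\textstyle\bigwedge^2}\mathsf W,$$
where $\operatorname{adj}Q$ is the adjugate matrix. The element $\theta$ does not depend on the basis. The numbers
$$C_q=\Big|\int_{Y'}\theta^q\wedge c_1(A)^{l-q}\Big|\qquad(1\le q\le l)$$
depend only on the oriented manifold $Y$, the class $c_1(A)$ and the subgroups $\ker\rho\subset\pi_1(Y')$. Hence they are independent of $\tau$.

Now assume that $\mathsf W$ is a Hodge substructure. It defines a quotient $B$ of $\operatorname{Alb}(Y')$ with $H^1(B,\mathbb Z)=\mathsf W$, and a non-constant morphism $\alpha\colon Y'\to B$. By the Hodge–Riemann relations, $Q$ polarizes $\mathsf W$ up to sign. So one of $\pm\theta\in H^2(B,\mathbb Z)$ is an ample class, being a multiple of the dual polarization.

Let $q=\dim\alpha(Y')$. This ample class has positive integral degree on $\alpha(Y')$. By the projection formula, a general fiber of $\alpha$ has $A$-degree at most $C_q$.

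The deck group $N/N'$ preserves $\mathsf W$, so it permutes the fibers of $\alpha$. The images in $Y$ of the components of the general fibers of $\alpha$ are therefore the general fibers of a fibration $u$ with $q$-dimensional base. They have degree at most $C_q$.

Finally, let $V\subset Y$ be a subvariety with $\rho(V)$ finite. Then $\mathsf W$ restricts to zero on a resolution of each component of the preimage of $V$ in $Y'$, so $\alpha$ contracts these components. Hence $u$ factors through $\mathrm{sh}_\rho$. ∎

We now consider the following situation.

> $(*)$ $S$ is a scheme of finite type over $\mathbb C$, and $\mathcal X\subset\mathbb P^r\times S$ is a closed subscheme such that $f\colon\mathcal X\to S$ is smooth with connected $n$-dimensional fibers.

For a constant $C$, the subvarieties of degree at most $C$ in the fibers of $f$ form a bounded family. By resolution of the generic member and Noetherian induction, we obtain

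- a finite disjoint union $T_C$ of smooth varieties, with a morphism $\tau\mapsto s(\tau)$ to $S$,
- a smooth projective morphism $\mathcal Y_C\to T_C$ with connected fibers, and
- a $T_C$-morphism $\mathcal Y_C\to\mathcal X\times_ST_C$,

such that each $Y_\tau\to X_{s(\tau)}$ is birational onto its image, and every subvariety of degree at most $C$ of a fiber of $f$ occurs as such an image.

By Ehresmann's theorem, the kernels of the homomorphisms
$$\rho_\tau\colon\pi_1(Y_\tau)\to\Gamma(X_{s(\tau)})$$
correspond under parallel transport. In particular, the isomorphism class of the image is constant on each component of $T_C$.

**Theorem 2.3.** *In the situation $(*)$, the degree of the general fiber of $\mathrm{sh}_{X_s}$ is bounded independently of $s\in S$.*

*Proof.* We need only consider those $s$ with $\gamma d(X_s)<n$. For these we prove the following by induction on $k$.

**Claim.** *There is a constant $C_k$ such that each $X_s$ has a fibration $g\colon X_s\dashrightarrow Z$ which factors through $\mathrm{sh}_{X_s}$, satisfies $\dim Z\ge\min\{k,\gamma d(X_s)\}$, and has general fiber of degree at most $C_k$.*

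For $k=0$ take the constant map. Assume the Claim for $k$, and consider $\mathcal Y_{C_k}\to T_{C_k}$. Choose a relatively very ample $A$ such that $A\otimes\mathcal O_{\mathbb P^r}(-1)$ is relatively ample. Apply Proposition 2.2 to each component of $T_{C_k}$ on which $\rho_\tau$ has infinite image. Let $C\ge1$ be an upper bound for the finitely many constants so obtained.

Take $s$ and $g$ as in the Claim. If $\dim Z=\gamma d(X_s)$, we keep $g$. Otherwise, let $G$ be a very general fiber of $g$. It is the birational image of some $Y_\tau$ with $s(\tau)=s$. By Theorem 1.1, $\mathrm{sh}_{\rho_\tau}$ is the restriction of $\mathrm{sh}_{X_s}$ to $G$. This map is not constant, so $\rho_\tau$ has infinite image.

The Hodge condition of Proposition 2.2 holds at $\tau$ by Theorem 1.8. Hence $G$ has a non-constant fibration which factors through $\mathrm{sh}_{X_s}|_G$ and whose general fiber has $A$-degree at most $C$. By the choice of $A$, this fiber also has degree at most $C$ in $\mathbb P^r$. Lemma 1.9 now gives the Claim for $k+1$, with $C_{k+1}=\max\{C_k,C^n\}$.

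For $k=n$, the fibration $g$ is $\mathrm{sh}_{X_s}$. ∎

**Corollary 2.4.** *Let $f\colon\mathcal X\to S$ be a smooth projective morphism with connected fibers, and put $S_d=\{s\in S\mid\gamma d(X_s)\le d\}$.*

1. *If $f$ is a morphism of schemes of finite type over $\mathbb C$, then $S_d$ is Zariski closed.*
2. *If $f$ is a morphism of complex spaces, then $S_d$ is a closed analytic subset.*

*In particular, the set of $s$ for which $X_s$ has big fundamental group is open.*

*Proof.* (1) The assertion is local on $S$, so we may assume $(*)$. Let $C$ be the bound of Theorem 2.3. Let $T$ be the union of the components of $T_C$ on which $\rho_\tau$ has finite image and $\dim Y_\tau\ge n-d$. Let $\mathcal Y\to T$ be the restricted family, and let $E\subset\mathcal X$ be the Zariski closure of the image of $\mathcal Y$.

If $s\in S_d$, the general fibers of $\mathrm{sh}_{X_s}$ occur in $\mathcal Y$, so $X_s\subset E$. Since $f$ is open, we get $f^{-1}(\overline{S_d})\subset E$.

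By Theorem 1.1, it now suffices to show that every $x\in E$ lies on a subvariety of $X_{f(x)}$ of dimension at least $n-d$ with finite image in $\Gamma(X_{f(x)})$.

Choose a smooth pointed curve $(R,0)$ and a morphism $R\setminus\{0\}\to\mathcal Y$ whose composite with $\mathcal Y\to\mathcal X$ extends to $R$ and sends $0$ to $x$. Extend $\mathcal Y\times_T(R\setminus\{0\})$ to a smooth variety $\mathcal V$, projective over $R$, with a morphism to $\mathcal X_R=\mathcal X\times_SR$. By construction, $\mathcal V\to R$ has a section.

Let $\mathbb D\subset R$ be a small disk around $0$, and take $t\in\mathbb D\setminus\{0\}$. The group $\pi_1(\mathcal V_{\mathbb D\setminus\{0\}})$ surjects onto $\pi_1(\mathcal V_{\mathbb D})$. It is generated by $\pi_1(\mathcal V_t)$ and a loop in the section, and this loop is contractible in $\mathcal V_{\mathbb D}$. Hence $\pi_1(\mathcal V_t)\to\pi_1(\mathcal V_{\mathbb D})$ is onto.

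Since $\pi_1(X_t)\simeq\pi_1(\mathcal X_{\mathbb D})\simeq\pi_1(X_0)$, it follows that every component of $\mathcal V_0$ has finite image in $\Gamma(X_0)$.

The image of $\mathcal V$ in $\mathcal X_R$ is irreducible, dominates $R$, and has dimension at least $n-d+1$. So a component $V$ of its central fiber through $x$ has dimension at least $n-d$. Some component of $\mathcal V_0$ dominates $V$. A dominant morphism of normal varieties induces a map of fundamental groups with image of finite index. Therefore $V$ has finite image in $\Gamma(X_0)$, as required.

(2) Locally on $S$, the family is the pull-back by a holomorphic map of the universal family over an open subscheme of a Hilbert scheme. Apply (1) to that family. ∎

**Corollary 2.5.** *A smooth projective variety with big fundamental group has arbitrarily small deformations which are defined over $\overline{\mathbb Q}$ and have big fundamental group.*

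*Proof.* The $\overline{\mathbb Q}$-points of the Hilbert scheme are dense in the classical topology. Apply Corollary 2.4. ∎

## 3. Some examples

**Example 3.1.** The Main Theorem fails for arbitrary quotients of the fundamental group.

Consider the universal family of marked principally polarized abelian surfaces $B_J=(\mathbb R^4/\mathbb Z^4,J)$ over the Siegel space, and fix a surjection $\rho\colon\mathbb Z^4\to\mathbb Z$. If $B_J$ is simple, the fundamental group of the normalization of any curve has image of finite index in $\mathbb Z^4$. So $\mathrm{sh}_\rho$ is birational for a dense set of $J$.

On the other hand, put $K=\ker\rho_{\mathbb R}$. For every $J$, the intersection $K\cap JK$ is a complex line, hence a symplectic plane. It can be approximated by rational planes $P\subset K$. The group $Sp(4,\mathbb R)$ acts transitively on symplectic planes, so such a $P$ is a complex line for some $J'$ close to $J$.

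Then $B_{J'}$ is covered by elliptic curves with trivial image under $\rho$. Thus the set of $J$ for which $\mathrm{sh}_\rho$ is not birational is dense as well. Here $H^1(\mathbb Z,\mathbb Q)$ has dimension one and is never a Hodge substructure. Theorem 1.8 excludes this behavior for $\Gamma(X)$.

**Example 3.2.** In Case 1 of Proposition 2.2, pseudo-effectivity of $K_Z+\Delta$ would not suffice for a degree bound.

Let $E$ be an elliptic curve, and give $E\times E$ the product principal polarization. For coprime integers $a$ and $b$, the fibration $(x,y)\mapsto ax+by$ has good base $(E,0)$, and its fibers have degree $a^2+b^2$. This is why bases which are not of general type are treated through Theorems 1.7 and 1.8.
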